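\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\GIP}{\mathrm{GIP}}
\newcommand{\DISJ}{\mathrm{DISJ}}
\newcommand{\XOR}{\mathrm{XOR}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Tt}{\widetilde{\Theta}}

\begin{document}

\title{Generalized inner product with half as many parties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that each of $k$ parties has $n$ bits on its forehead. Babai, Nisan
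and Szegedy proved that the generalized inner product of these strings
requires $\Omega(n/4^k)$ bits of communication. Grolmusz gave a protocol
with $O(k(1+n/2^k))$ bits in 1994. We close this gap for randomized
protocols, up to logarithmic factors: there is a simultaneous protocol with
$O((1+n/4^k)\,k\log k\log n)$ bits. The same bound holds for set
disjointness, and for any symmetric function composed with any function of
$k$ bits. In particular, generalized inner product and disjointness both
become easy at $\frac12\log_2 n$ parties, where earlier protocols needed
about $\log_2 n$.

Like the approach of Gowers and Viola to interleaved group products,
ours ties communication to the mixing of a random walk, and we use it to
obtain protocols as well as lower bounds. As further results we determine,
up to factors polynomial in $k$ and $\log n$, the randomized complexity of
every symmetric XOR function and the quantum complexity of disjointness.
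\end{abstract}

\section{Introduction and our results}

Let $x$ be a $k\times n$ matrix of bits, where $k,n\ge2$, and let $N(x)$ be
the number of its columns that consist entirely of ones. There are $k$
parties, and party $i$ sees every row except row $i$. This is the
number-on-forehead model \cite{CFL83}. We ask how many bits the parties must
write on a blackboard in order to learn $N(x)$, or its parity, or whether it
is zero. The second problem is \emph{generalized inner product} ($\GIP$) and
the third is \emph{set disjointness} ($\DISJ$). They are the standard hard
problems of the model, and many lower bounds for circuits and proof systems
are derived from them. In those applications it matters how large $k$ can
be.

Consider first the two extremes. For $k=2$ all three problems require
$\Omega(n)$ bits. For $2^{k-1}>n$ they are all easy. Indeed, party 1 can
then name a pattern in $\zo^k$ that does not occur as a column. If two
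patterns differ only in position $i$, then party $i$ knows the sum of their
numbers of occurrences. So the parties can recover $N(x)$ by following a
path from the missing pattern to the all-ones pattern.

Between the extremes there are two classical results. To state them we fix
some notation.

\begin{notation}
We write $R(F)$ for the communication complexity of $F$ with public coins
and error at most $1/3$ on every input. The output must be determined by the
blackboard and the coins. A protocol is \emph{simultaneous} if each party
sends a single message to a referee, without seeing the other messages. The
referee sees the coins but not the input. Logarithms are to base $2$, and
$\Ot$ and $\Tt$ hide factors polynomial in $k$ and $\log n$.
\end{notation}

\begin{theorem}[\cite{BNS92}]\label{t-bns}
$R(\GIP)=\Omega(n/4^k)$.
\end{theorem}

\begin{theorem}[\cite{Gro94}]\label{t-grolmusz}
$\GIP$ has a deterministic protocol with $O(k(1+n/2^k))$ bits.
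\end{theorem}

The second theorem applies the missing-pattern argument to one block of
columns at a time. Upper bounds of $\Ot(1+n/2^k)$ are known for many related
functions, including $\DISJ$ \cite{BGKL03,ACFN15}, and Podolskii and
Sherstov \cite{PS20} determined $R(\GIP)$ and $R(\DISJ)$ for all
$k\ge\log n$. For smaller $k$ the gap between $4^k$ and $2^k$ has, to our
knowledge, not been narrowed. At $k=\frac12\log n$, for example, Theorem
\ref{t-bns} is trivial, while Theorem \ref{t-grolmusz} uses more than
$\sqrt n$ bits.

\paragraph{Randomized protocols.}
Our main result is that the lower bound is the correct one, up to
logarithmic factors.

\begin{theorem}\label{t-main}
Let $0<\delta<1/2$. There is a simultaneous protocol that on every input $x$
outputs $N(x)$ with probability at least $1-\delta$, and that communicates
\[ O\big((1+n/4^k)\cdot k\log k\cdot\log(n/\delta)\big) \]
bits. Consequently $R(\GIP)=\Tt(1+n/4^k)$.
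\end{theorem}

Because of the factor $\log n$, this improves on Theorem \ref{t-grolmusz}
only when $k$ exceeds about $\log\log n$. If we ask instead for the best
advantage over random guessing, then we get the right exponent for every
$k$, including constant $k$.

\begin{theorem}\label{t-advantage}
There is a simultaneous protocol with $O(k\log k)$ bits and output
$P(x)\in\{-1,1\}$ such that for every $x$,
\[ \E\big[(-1)^{N(x)}P(x)\big]\ \ge\ \tfrac12\cos(\pi/2^k)^n\ \ge\
\tfrac12\exp(-6n/4^k). \]
\end{theorem}

For comparison, the method of \cite{BNS92} shows that on a uniform input no
$c$-bit protocol achieves more than $2^c\exp(-2n/4^k)$; see Lemma
\ref{l-correlation}.

\paragraph{Communication and mixing.}
The idea behind the proofs has a parallel in the work of Gowers and Viola
\cite{GV19} on products, taken column by column, of matrices of elements of
$\mathrm{SL}(2,q)$. They consider the \emph{cube} of $2^k$ inputs obtained
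by choosing each row from one of two given matrices. The $2^k$ resulting
products perform a random walk with one independent step for each column. If
that walk mixes, then the problem is hard.

We use a similar walk in both directions, over the integers in place of
$\mathrm{SL}(2,q)$. Take the cube spanned by $x$ and its complement, and let
$W$ be the alternating sum of the $2^k$ values of $N$ on it. Each column
contributes $\pm1$ to $W$. We shall see that $N(x)-2^{-k}W$ is a sum of $k$
numbers, each known to one party. So the parties lack only $W$. Now give the
columns random signs. This preserves the parity of $N(x)$, and it turns $W$
into a simple random walk, whatever the input. Finding the parity then
amounts to deciding at which of two opposite points of a cycle of length
$2^{k+1}$ the walk started. That is possible until the walk has spread
around the cycle, which takes about $4^k$ steps.

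This point of view resembles that of \cite{GV19}; the estimates there
for non-abelian groups are not needed. Several other ingredients have
precedents. The use of cubes for lower bounds goes back to
\cite{BNS92,CT93,Raz00}. The fact that the parties' pattern counts leave a
single, alternating degree of freedom underlies \cite{Gro94,BGKL03}.
Bhowmick and Lovett \cite{BL15} used phases whose order is a power of two,
that is, nonclassical polynomials, to show that correlation bounds under the
uniform distribution break down at logarithmic degree. Finding a carry from
$O(\log k)$ leading bits per party appears in \cite{BDHT99}. Finally, we
pass from parity to the exact count by repeated subsampling, in the manner
of the probabilistic polynomials of Alman and Williams \cite{AW15}.

\subsection{Composed functions}

Let $f:\{0,\dots,n\}\to\zo$ and $g:\zo^k\to\zo$. Write $x_1,\dots,x_n$ for
the columns of $x$, and set
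\[ (f\circ g)(x):=f\big(g(x_1)+\dots+g(x_n)\big). \]
These functions were studied in \cite{BGKL03,ACFN15}. Two parameters govern
our bounds for them.

\begin{definition}
Let $\Delta(g):=\big|\sum_{v\in\zo^k}(-1)^{|v|}g(v)\big|$, where $|v|$ is
the Hamming weight. Let $r(f,g)$ be the largest value of $\min(w,n-w)$ over
all $0\le w\le n-\Delta(g)$ with $f(w)\ne f(w+\Delta(g))$, and let it be $0$
if there is no such $w$.
\end{definition}

\begin{theorem}\label{t-composed}
For all $f$ and $g$ the following hold, with absolute implied constants.

(1) $R(f\circ g)=O\big((1+n/4^k)\,k\log k\log n\big)$, by a simultaneous
protocol.

(2) $R(f\circ g)\ge\Omega\big(r(f,g)/4^k\big)-O(\log n)$.
\end{theorem}

Ada, Chattopadhyay, Fawzi and Nguyen \cite{ACFN15} proved lower bounds of
the shape (2) when $f$ is majority or a test for divisibility by a fixed
integer. Their efficient protocols need about $\log n$ parties. With Theorem
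\ref{t-composed} the two sides meet.

\begin{corollary}\label{c-maj-mod}
Suppose either that $f$ is majority and $\Delta(g)\ne0$, or that $f$ is the
indicator of the multiples of some $m\le n/2$ that does not divide
$\Delta(g)$. Then $R(f\circ g)=\Tt(1+n/4^k)$.
\end{corollary}

When $g$ is the parity function we can treat every $f$. Here
$\Delta(\XOR)=2^{k-1}$. The case $k=2$ of the next theorem is due to Zhang
and Shi \cite{ZS09}.

\begin{theorem}\label{t-xor}
For every non-constant $f$ we have
$R(f\circ\XOR)=\Tt\big(1+r(f,\XOR)/4^k\big)$.
\end{theorem}

\paragraph{Application to disjointness.}
Sherstov \cite{She14} proved that $\DISJ$ requires
$\Omega(\sqrt n/(2^kk))$ communication, both for randomized protocols and
for bounded-error quantum protocols. Together with Theorem \ref{t-main},
this locates the number of parties at which the problem becomes easy. For
$k\le\log n$, each of $R(\DISJ)$ and $R(\GIP)$ is polylogarithmic in $n$ if
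and only if
\[ k\ge\tfrac12\log n-O(\log\log n). \]
For quantum protocols we can match Sherstov's bound for every $k$.

\begin{corollary}\label{c-quantum}
The bounded-error quantum communication complexity of $\DISJ$ is
$\Tt(1+\sqrt n/2^k)$.
\end{corollary}

\paragraph{Application to threshold circuits.}
H{\aa}stad and Goldmann \cite{HG91} deduced from \cite{BNS92} that a
depth-three unweighted threshold circuit with bottom fan-in $k-1$ needs size
$2^{\Omega(n/(k4^k))}$ to compute $\GIP$. This bound expires at
$k=\frac12\log n$. It turns out that at that point the function has circuits
of polynomial size.

\begin{corollary}\label{c-circuits}
$\GIP$ has depth-three unweighted threshold circuits with bottom fan-in at
most $k-1$ and with $(2^kn)^{O(1)}\,2^{O(n/4^k)}$ wires.
\end{corollary}

Three questions are left open. We do not know whether deterministic
protocols can achieve $\Ot(1+n/4^k)$, which for $\DISJ$ would match the
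lower bound of Rao and Yehudayoff \cite{RY15}. We do not know whether the
factor $\log n$ in Theorem \ref{t-main} can be removed. And below
$\frac12\log n$ parties, $R(\DISJ)$ is determined only to within a square.
By Corollary \ref{c-quantum}, a substantially better lower bound would have
to distinguish classical from quantum protocols; see \cite{WWY26} for a
recent separation of this kind for another problem.

\paragraph{Organization.}
In \S\ref{s-walk} we isolate the random walk and prove Theorem
\ref{t-advantage}. In \S\ref{s-count} we prove Theorem \ref{t-main} and
Theorem \ref{t-composed}.(1). Theorem \ref{t-composed}.(2) and Corollary
\ref{c-maj-mod} are proved in \S\ref{s-lower}, and Theorem \ref{t-xor} in
\S\ref{s-xor}. The two applications are in \S\ref{s-misc}.

\section{Reducing Theorem \ref{t-advantage} to a random walk}\label{s-walk}

Here we split the count into terms known to single parties and a remainder,
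and we show that random signs make the remainder a simple random walk.
Throughout, $e(t):=\exp(2\pi\sqrt{-1}\,t)$. For $v\in\zo^k$ define
\[ a(v):=\prod_{l}v_l,\qquad \sigma(v):=\prod_{l}(2v_l-1),\qquad
c_i(v):=\prod_{l<i}(2v_l-1)\prod_{l>i}2v_l. \]
Thus $N(x)=\sum_ja(x_j)$, and $c_i$ does not depend on $v_i$. The sign
$\sigma(v)$ equals $\sum_{\omega\in\zo^k}(-1)^{|\omega|}a(v\oplus\omega)$,
the alternating sum of $a$ over the cube spanned by $v$ and its complement.

\begin{definition}
A \emph{signed block} is a set $B$ of columns together with signs
$\eps_j\in\{-1,1\}$ for $j\in B$. Given an input $x$, we put
\[ N_B:=\sum_{j\in B}\eps_ja(x_j),\qquad
W_B:=\sum_{j\in B}\eps_j\sigma(x_j),\qquad
\theta_{i,B}:=2^{-k}\sum_{j\in B}\eps_jc_i(x_j). \]
\end{definition}

If the signed block is public, then party $i$ can compute $\theta_{i,B}$.

\begin{lemma}\label{l-identity}
For every input and every signed block,
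$\sum_{i=1}^k\theta_{i,B}=N_B-2^{-k}W_B$.
\end{lemma}

\begin{proof}
For $0\le i\le k$ let $p_i(v):=\prod_{l\le i}(2v_l-1)\prod_{l>i}2v_l$. Then
$p_0=2^ka$ and $p_k=\sigma$, and
\[ p_{i-1}(v)-p_i(v)=\big(2v_i-(2v_i-1)\big)c_i(v)=c_i(v). \]
Summing over $i$ gives $\sum_ic_i=2^ka-\sigma$. Evaluate this at $x_j$,
multiply by $2^{-k}\eps_j$, and sum over $j\in B$.
\end{proof}

\begin{lemma}\label{l-cosine}
Let $B$ consist of all $n$ columns, with independent uniform signs. Then for
every input $x$,
\[ \E_\eps\prod_{i=1}^ke(\theta_{i,B}/2)=(-1)^{N(x)}\cos(\pi/2^k)^n. \]
\end{lemma}

\begin{proof}
We have $N_B\equiv N(x)\pmod 2$. So by Lemma \ref{l-identity} the product
equals $(-1)^{N(x)}e(-W_B/2^{k+1})$. For fixed $x$ the terms
$\eps_j\sigma(x_j)$ of $W_B$ are independent uniform signs, and each
contributes a factor $\cos(\pi/2^k)$ to the expectation.
\end{proof}

It remains to encode each phase in few bits.

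\begin{proof}[Proof of Theorem \ref{t-advantage}]
The public coins choose $B$ as in Lemma \ref{l-cosine}. The convex hull of
the $4k$-th roots of unity contains the disc of radius
$\gamma:=\cos(\pi/(4k))$ about the origin. Hence party $i$ can use fresh
coins to sample a $4k$-th root of unity $Z_i$ whose expectation, given $B$,
is $\gamma\,e(\theta_{i,B}/2)$. It sends $Z_i$, which takes
$\lceil\log 4k\rceil$ bits. The referee outputs a random sign with
expectation $\mathrm{Re}\prod_iZ_i$.

Given $B$ the $Z_i$ are independent, so Lemma \ref{l-cosine} yields
\[ \E\big[(-1)^{N(x)}P(x)\big]=\gamma^k\cos(\pi/2^k)^n. \]
We have $\gamma^k\ge1-\pi^2/(32k)\ge1/2$. The last inequality of the theorem
holds because $\cos t\ge\exp(-0.6t^2)$ for $0\le t\le\pi/4$.
\end{proof}

\section{Boosting parity to an exact count}\label{s-count}

We now prove Theorem \ref{t-main}. To obtain small error we cut the columns
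into blocks so short that the walk is unlikely to travel far in any of them.
To obtain all of $N(x)$ we repeat this on half of the columns, then on a
quarter, and so on.

\begin{definition}
A signed block $B$ is \emph{good} for $x$ if $|W_B|\le2^{k-2}$.
\end{definition}

Since $k\ge2$, a block of one column is always good. The next lemma shows
that a good block costs $O(k\log k)$ bits, however long it is.

\begin{lemma}\label{l-carry}
Let $\mathcal B$ be a public list of $T$ signed blocks, let $\lambda_B$ for
$B\in\mathcal B$ be public integers, and let $Q\ge2$. There is a
deterministic simultaneous protocol with
$k(T\lceil\log4k\rceil+\lceil\log Q\rceil)$ bits that outputs
$\sum_B\lambda_BN_B$ modulo $Q$ whenever all the blocks are good.
\end{lemma}

\begin{proof}
Party $i$ writes $\theta_{i,B}=m_{i,B}+\phi_{i,B}$ with $m_{i,B}\in\Z$ and
$0\le\phi_{i,B}<1$. For each $B$ it sends the number $\phi'_{i,B}$ obtained
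by rounding $\phi_{i,B}$ down to a multiple of $1/(4k)$. It also sends the
single number $\sum_B\lambda_Bm_{i,B}$ modulo $Q$.

Let $\kappa_B:=N_B-\sum_im_{i,B}$, which is an integer. If $B$ is good, then
by Lemma \ref{l-identity}
\[ \Big|\kappa_B-\sum_i\phi'_{i,B}\Big|\le
2^{-k}|W_B|+\sum_i(\phi_{i,B}-\phi'_{i,B})<\frac14+\frac14. \]
So the referee finds each $\kappa_B$ by rounding. This suffices, because
\[ \sum_B\lambda_BN_B=\sum_B\lambda_B\kappa_B+\sum_i\sum_B\lambda_Bm_{i,B}.
\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Append zero columns so that there are $2^h<2n$ columns in all. For a set $S$
of columns write $N(S):=\sum_{j\in S}a(x_j)$.

We first choose the signs, using the public coins. Let $S_0$ be the set of
all columns. For $0\le l<h$, split $S_l$ into consecutive pairs.
Independently in each pair, give the sign $\eps^l_j=1$ to a uniformly chosen
member and the sign $-1$ to the other. Let $S_{l+1}$ be the set of columns
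that received $-1$. The set $S_h$ has one element, which gets the sign
$\eps_j^h=1$, and we put $S_{h+1}:=\emptyset$. For every $l\le h$ we have
$\sum_{j\in S_l}\eps_j^la(x_j)=N(S_l)-2N(S_{l+1})$. Telescoping gives
\begin{equation}\label{eq-levels}
N(x)=\sum_{l=0}^h2^l\sum_{j\in S_l}\eps^l_ja(x_j).
\end{equation}

Next we choose the blocks. Let $L:=\ln(8n/\delta)$. Let $s$ be the largest
positive even integer that is at most $4^k/(64L)$, and let $s:=1$ if there
is none. In both cases $s\ge4^k/(128L)$. Cut each $S_l$ into consecutive
blocks of $s$ columns, the last possibly shorter, and give them the signs
$\eps^l$. Since $\sum_l|S_l|<4n$, the total number $T$ of blocks satisfies
\[ T<4n\qquad\text{and}\qquad T\le4n/s+h+1=O\big((1+n/4^k)L\big). \]

Fix $x$. We claim that each block fails to be good with probability at most
$2\exp(-L)$. This is clear for a block of one column. Any other block is a
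union of at most $s/2$ of the pairs at its level $l$. Condition on $S_l$.
A pair $\{j,j'\}$ contributes $\pm(\sigma(x_j)-\sigma(x_{j'}))$ to $W_B$,
with a uniform sign. These contributions are independent, have mean zero,
and lie in $[-2,2]$. By Hoeffding's inequality,
\[ \Pr\big[|W_B|>2^{k-2}\big]\le2\exp\Big(-\frac{4^{k-2}}{4s}\Big)
=2\exp\Big(-\frac{4^k}{64s}\Big)\le2\exp(-L), \]
as claimed. Hence all the blocks are good except with probability at most
$8n\exp(-L)=\delta$.

Finally, apply Lemma \ref{l-carry} with $Q=n+1$, and with $\lambda_B=2^l$
for the blocks at level $l$. By \eqref{eq-levels} the referee obtains $N(x)$
modulo $n+1$, and hence $N(x)$. The communication is
$O((1+n/4^k)\,Lk\log k)$. The assertion about $R(\GIP)$ follows from this
and Theorem \ref{t-bns}.
\end{proof}

Other functions of a column reduce to $a$ by the following standard fact.

\begin{fact}\label{f-top}
Every $g:\zo^k\to\zo$ can be written as $g=\pm\Delta(g)\,a+\sum_ig_i$, where
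$g_i$ is integer-valued and does not depend on $v_i$.
\end{fact}

\begin{proof}
The multilinear polynomial that represents $g$ has integer coefficients, and
the coefficient of $v_1\cdots v_k$ is $\sum_v(-1)^{k-|v|}g(v)$. Every other
monomial omits some variable $v_i$, and we assign it to the first such $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-composed}.(1)]
Run the protocol of Theorem \ref{t-main} with $\delta=1/3$, and let party
$i$ also send $\sum_jg_i(x_j)$ modulo $n+1$. By Fact \ref{f-top} the referee
obtains $\sum_jg(x_j)$ modulo $n+1$, which determines that sum.
\end{proof}

\section{The lower bound for composed functions}\label{s-lower}

To prove Theorem \ref{t-composed}.(2) we use the walk in the same direction
as \cite{GV19}. A walk on $\Z$ cannot become uniform. However, its Fourier
coefficients decay at most frequencies, and we show that this prevents a
short protocol from distinguishing two typical sums that differ by
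$\Delta(g)$.

For two $k\times r$ matrices $x^0,x^1$ and for $\omega\in\zo^k$, let
$x^\omega$ be the matrix whose $i$-th row is that of $x^{\omega_i}$. We use
the following standard consequence of the Cauchy--Schwarz inequality. The
root on the right-hand side is the box norm of $e(\Phi)$.

\begin{lemma}[\cite{BNS92,CT93,Raz00,VW08}]\label{l-box}
Let $\Phi:\zo^{k\times r}\to\R$, and let $P$ be a $c$-bit protocol with
output in $\{-1,1\}$. Then, for uniform and independent $x,x^0,x^1$,
\[ \big|\E_xP(x)e(\Phi(x))\big|\le2^c\Big(\E_{x^0,x^1}\,
e\Big(\sum_{\omega}(-1)^{|\omega|}\Phi(x^\omega)\Big)\Big)^{1/2^k}. \]
\end{lemma}

By averaging, the same bound holds for randomized protocols. For the rest of
the section we write $\Delta:=\Delta(g)$ and $G(x):=\sum_{j\le r}g(x_j)$.
The next estimate is essentially in \cite{BNS92,ACFN15}.

\begin{lemma}\label{l-correlation}
For $P$ as above and every real $t$,
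\[ \big|\E_xP(x)e(tG(x))\big|\le
2^c\exp\big(-(1-\cos2\pi t\Delta)\,r/4^k\big). \]
\end{lemma}

\begin{proof}
The sum $\sum_\omega(-1)^{|\omega|}G(x^\omega)$ is a random walk with $r$
independent steps, one for each column. If the columns $x_j^0$ and $x_j^1$
agree in some row, then the terms of step $j$ cancel in pairs. Otherwise,
which happens with probability $2^{-k}$, we have
$x_j^\omega=x_j^0\oplus\omega$, and the step is $\Delta$ or $-\Delta$ with
equal probability. So for $\Phi=tG$ the expectation on the right in Lemma
\ref{l-box} equals
\[ \big(1-2^{-k}(1-\cos2\pi t\Delta)\big)^r
\le\exp\big(-(1-\cos2\pi t\Delta)\,r/2^k\big). \]
Now take the $2^k$-th root.
\end{proof}

This bound is useless when $t\Delta$ is close to an integer. We deal with
those frequencies by smoothing. For a summable $K:\Z\to\R$ write
$\widehat K(t):=\sum_uK(u)e(ut)$.

\begin{fact}\label{f-kernel}
There are a constant $0<\tau<1/4$ and a summable $K:\Z\to\R$ such that
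$\sum_u|K(u+1)-K(u)|\le1/6$, the function $\widehat K$ takes values in
$[0,1]$, and $\widehat K(t)=1$ whenever $t$ is within $\tau$ of an integer.
\end{fact}

\begin{proof}
Let $\rho:\R\to[0,1]$ be smooth, even, equal to $1$ on $[-1,1]$, and
supported in $[-2,2]$. Its Fourier transform $\psi$ is a real Schwartz
function. Put $K(u):=\tau\psi(\tau u)$. By Poisson summation,
$\widehat K(t)=\sum_{m\in\Z}\rho((t+m)/\tau)$, and for $\tau<1/4$ the
summands have disjoint supports. Also
$\sum_u|K(u+1)-K(u)|\le\tau\int|\psi'|$, which is at most $1/6$ for small
$\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-composed}.(2)]
Let $w$ attain $r:=r(f,g)$. We may assume that $r\ge1$ and, after
complementing $f$ if necessary, that $f(w)=1$ and $f(w+\Delta)=0$. Let $x$
be uniform in $\zo^{k\times r}$. Let $w_0$ be a most likely value of $G(x)$,
and let $p\ge1/(r+1)$ be its probability.

Since $\Delta\ne0$, the function $g$ takes both values. Also
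$0\le w-w_0\le n-r$. So we can fix $n-r$ further columns on exactly $w-w_0$
of which $g$ equals $1$. A $c$-bit protocol for $f\circ g$ then gives a
protocol $P$ for $f(G(x)+w-w_0)$. We let it output $1$ for the value $1$ and
$-1$ for the value $0$. For $u\in\Z$ define
\[ d(u):=\E\big[P(x)\cdot\mathbf 1[G(x)=u]\big], \]
where the expectation includes the coins. Then $|d(u)|\le p$ for all $u$.
Since $P$ errs with probability at most $1/3$, we have $d(w_0)\ge p/3$ and
$d(w_0+\Delta)\le0$.

Let $d'(u):=\sum_mK(m)\,d(u-m\Delta)$, with $K$ from Fact \ref{f-kernel}.
On the one hand,
\[ |d'(w_0+\Delta)-d'(w_0)|\le p\sum_m|K(m+1)-K(m)|\le p/6. \]
On the other hand, $\widehat{d'}(t)=\widehat K(t\Delta)\,\widehat d(t)$ and
$\widehat d(t)=\E[P(x)e(tG(x))]$. So Fourier inversion and Lemma
\ref{l-correlation} give, for every $u$,
\[ |d(u)-d'(u)|\le\int_0^1\big(1-\widehat K(t\Delta)\big)|\widehat d(t)|\,dt
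\le2^c\exp\big(-(1-\cos2\pi\tau)\,r/4^k\big). \]
Combining these estimates, we find that
\[ p/3\le d(w_0)-d(w_0+\Delta)\le
p/6+2^{c+1}\exp\big(-(1-\cos2\pi\tau)\,r/4^k\big). \]
Hence $c\ge\Omega(r/4^k)-\log(12(r+1))$.
\end{proof}

\subsection{Majority and divisibility}

\begin{proof}[Proof of Corollary \ref{c-maj-mod}]
The upper bound is Theorem \ref{t-composed}.(1). The function is not
constant, so $R(f\circ g)\ge1$. This gives the lower bound when $n<4^k$, and
it also lets us absorb an additive $O(\log n)$ into the notation $\Tt$. So
it is enough to show that $r(f,g)\ge n/4$ when $n\ge4^k$. In that case
$\Delta\le2^{k-1}\le n/8$. For majority, meaning that $f(w)=1$ exactly when
$w>n/2$, take $w=\lfloor n/2\rfloor$. For divisibility by $m$, take a
multiple $w$ of $m$ in $[n/4,3n/4]$.
\end{proof}

\section{XOR functions: Proof of Theorem \ref{t-xor}}\label{s-xor}

The lower bound follows from Theorem \ref{t-composed}.(2) and
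$R(f\circ\XOR)\ge1$. For the upper bound we use a version of the protocol of
\S\ref{s-count} in which the walk moves only at columns of odd weight.

Let $M:=2^{k-1}$ and $r:=r(f,\XOR)$, and let $y\in\zo^n$ be the vector of
column parities. By Fact \ref{f-top}, for any public $\alpha\in\Z^n$ the
parties can announce $\sum_j\alpha_jy_j$ modulo $M$ using fewer than $k^2$
bits. Call this a \emph{query}. Since $M$ is even, a query can return the
parity of any subset of the bits of $y$.

\begin{lemma}\label{l-sparse}
There is a randomized procedure that makes $\Ot(1+r/4^k)$ queries and, with
probability at least $0.9$, either outputs $|y|$ or reports correctly that
$|y|>r$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t-xor} assuming Lemma \ref{l-sparse}]
Run the procedure on $y$ and on its complement, which arises by
complementing one row of $x$. With probability at least $0.8$ both runs are
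correct. If either outputs a weight, then we know $f(|y|)$. Otherwise
$r<|y|<n-r$. By the definition of $r$, in this range $f$ depends only on the
residue modulo $M$, and one more query gives that residue.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-sparse}]
Let $U:=1000(r+1)$. First sample a set $J$ that contains each column
independently with probability $1/(100(r+1))$. Query the parities of $y$ on
ten uniform subsets of $J$, and report that $|y|>r$ if any of them is odd.
If $|y|\le r$, this report is made with probability at most $0.01$. If
$|y|>U$, it is made except with probability $\exp(-10)+2^{-10}$. So it
remains to compute $|y|$, with error at most $0.02$, when $|y|\le U$.

Let $L:=C\log n$ for a large absolute constant $C$. Suppose first that
$M\le L$. There are at most $(n+1)^U$ vectors of weight at most $U$, so
$\lceil U\log(n+1)\rceil+10$ random parities identify $y$ except with
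probability $2^{-10}$. Since $4^k=O(\log^2n)$, this number of queries is
$\Ot(1+r/4^k)$.

Now suppose that $M>L$. Let $S_0$ be the set of all columns, and let
$h:=\lceil\log n\rceil+7$. For $0\le l<h$ give the columns in $S_l$
independent uniform signs $\eps^l_j$, and let $S_{l+1}$ consist of those
that receive $-1$. Independently of this, place each column in one of
$b:=\lceil UL/M^2\rceil\le U$ buckets, uniformly at random. Let
$Z_{l,\beta}$ be the sum of $\eps^l_jy_j$ over the columns of $S_l$ in
bucket $\beta$. Except with probability $2^{-7}$ the set $S_h$ is empty, and
then, as in \eqref{eq-levels},
\[ |y|=\sum_{l<h}2^l\sum_{\beta\le b}Z_{l,\beta}. \]

The random choices for different columns are independent. Hence
$Z_{l,\beta}$ is a sum of independent symmetric variables with values in
$\{-1,0,1\}$, of total variance at most $U/b\le M^2/L$. Bernstein's
inequality and the assumption $M>L$ give
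\[ \Pr\big[|Z_{l,\beta}|\ge M/2\big]\le
2\exp\Big(-\frac{M^2/4}{2M^2/L+M/3}\Big)\le2\exp(-L/10). \]
There are $hb=O(n\log n)$ pairs $(l,\beta)$. So if $C$ is large, then with
probability at least $0.99$ we have $|Z_{l,\beta}|<M/2$ for all of them. In
that case one query determines each $Z_{l,\beta}$. The number of queries is
$hb=\Ot(1+r/4^k)$.
\end{proof}

\section{Quantum protocols and threshold circuits}\label{s-misc}

We finish with the two applications. The first combines Theorem \ref{t-main}
with the distributed version of Grover's search due to Buhrman, Cleve and
Wigderson \cite{BCW98}. In the quantum model any party may send qubits to
any other.

\begin{proof}[Proof of Corollary \ref{c-quantum}]
The lower bound is the theorem of \cite{She14} quoted in the introduction.
For the upper bound, split the columns into $b:=\lceil n/4^k\rceil$ groups
of at most $4^k$ columns. On each group, the protocol of Theorem
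\ref{t-main} with $\delta=1/(100b)$ uses $\Ot(1)$ bits. Fix its coins for
all the groups. With probability at least $0.99$ it is then correct on every
group.

Party 1 uses Grover's search to decide, with error at most $0.1$, whether
some group has a non-zero count. This takes $O(\sqrt b)$ oracle calls. To
implement a call, the register that holds the index of the group visits each
party, and each party appends its message for that group. Party 1 computes
the referee's output and applies the corresponding phase. Then the registers
visit the parties again so that the messages can be erased. A call costs
$\Ot(1)$ qubits, so the total is $\Ot(1+\sqrt n/2^k)$. By Newman's argument
\cite{New91}, the public coins can be replaced by $O(\log(kn))$ private
coins that party 1 sends to the others.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-circuits}]
For $\eps\in\{-1,1\}^n$ let
$A_\eps(x):=\sum_j\eps_j(2^ka(x_j)-\sigma(x_j))$. The monomials of degree
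$k$ cancel. So $A_\eps$ is an integer combination of conjunctions of at most
$k-1$ input bits, and the absolute values of its coefficients sum to at most
$H:=3^kn$. Let $\beta:=\cos(\pi/2^k)^n\ge\exp(-6n/4^k)$. Lemmas
\ref{l-identity} and \ref{l-cosine} show that
\[ \E_\eps\cos\big(\pi A_\eps(x)/2^k\big)=(-1)^{N(x)}\beta. \]

Choose $\eps$ uniformly, and choose $u$ uniformly in $[-1,1]$. Let $Y(x)$ be
$1$ if $\cos(\pi A_\eps(x)/2^k)\ge u$ and $-1$ otherwise. Then
$\E\,Y(x)=(-1)^{N(x)}\beta$ for every $x$. By Hoeffding's inequality and a
union bound over the $2^{kn}$ inputs, there are $O(kn/\beta^2)$ choices of
$Y$ whose sum has the sign $(-1)^{N(x)}$ for every $x$.

Each $Y$ is a function of the integer $A_\eps(x)\in[-H,H]$. It therefore
equals $\pm1$ plus a combination, with coefficients in $\{-2,0,2\}$, of the
$2H$ indicators of $A_\eps(x)\ge t$ for $-H<t\le H$. Each indicator is a
threshold of conjunctions, and the sign of the sum of the $Y$ is a threshold
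of these indicators. Integer weights are realized by repeated and negated
wires. The number of wires is $(kH)^{O(1)}/\beta^2$, as required.
\end{proof}

{\small
\begin{thebibliography}{BDHT99}

\bibitem[ACFN15]{ACFN15}
A.~Ada, A.~Chattopadhyay, O.~Fawzi, and P.~Nguyen.
The NOF multiparty communication complexity of composed functions.
\emph{Computational Complexity}, 24, 2015.

\bibitem[AW15]{AW15}
J.~Alman and R.~Williams.
Probabilistic polynomials and Hamming nearest neighbors.
In \emph{FOCS}, 2015.

\bibitem[BCW98]{BCW98}
H.~Buhrman, R.~Cleve, and A.~Wigderson.
Quantum vs.\ classical communication and computation.
In \emph{STOC}, 1998.

\bibitem[BDHT99]{BDHT99}
H.~Buhrman, W.~van Dam, P.~H{\o}yer, and A.~Tapp.
Multiparty quantum communication complexity.
\emph{Physical Review A}, 60, 1999.

\bibitem[BGKL03]{BGKL03}
L.~Babai, A.~G\'al, P.~G.~Kimmel, and S.~V.~Lokam.
Communication complexity of simultaneous messages.
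\emph{SIAM J.\ Comput.}, 33, 2003.

\bibitem[BL15]{BL15}
A.~Bhowmick and S.~Lovett.
Nonclassical polynomials as a barrier to polynomial lower bounds.
In \emph{CCC}, 2015.

\bibitem[BNS92]{BNS92}
L.~Babai, N.~Nisan, and M.~Szegedy.
Multiparty protocols, pseudorandom generators for logspace, and time-space
trade-offs.
\emph{J.\ Comput.\ System Sci.}, 45, 1992.

\bibitem[CFL83]{CFL83}
A.~K.~Chandra, M.~L.~Furst, and R.~J.~Lipton.
Multi-party protocols.
In \emph{STOC}, 1983.

\bibitem[CT93]{CT93}
F.~R.~K.~Chung and P.~Tetali.
Communication complexity and quasi randomness.
\emph{SIAM J.\ Discrete Math.}, 6, 1993.

\bibitem[Gro94]{Gro94}
V.~Grolmusz.
The BNS lower bound for multi-party protocols is nearly optimal.
\emph{Information and Computation}, 112, 1994.

\bibitem[GV19]{GV19}
W.~T.~Gowers and E.~Viola.
Interleaved group products.
\emph{SIAM J.\ Comput.}, 48, 2019.

\bibitem[HG91]{HG91}
J.~H{\aa}stad and M.~Goldmann.
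On the power of small-depth threshold circuits.
\emph{Computational Complexity}, 1, 1991.

\bibitem[New91]{New91}
I.~Newman.
Private vs.\ common random bits in communication complexity.
\emph{Information Processing Letters}, 39, 1991.

\bibitem[PS20]{PS20}
V.~V.~Podolskii and A.~A.~Sherstov.
Inner product and set disjointness: beyond logarithmically many parties.
\emph{ACM Trans.\ Comput.\ Theory}, 12, 2020.

\bibitem[Raz00]{Raz00}
R.~Raz.
The BNS-Chung criterion for multi-party communication complexity.
\emph{Computational Complexity}, 9, 2000.

\bibitem[RY15]{RY15}
A.~Rao and A.~Yehudayoff.
Simplified lower bounds on the multiparty communication complexity of
disjointness.
In \emph{CCC}, 2015.

\bibitem[She14]{She14}
A.~A.~Sherstov.
Communication lower bounds using directional derivatives.
\emph{J.\ ACM}, 61, 2014.

\bibitem[VW08]{VW08}
E.~Viola and A.~Wigderson.
Norms, XOR lemmas, and lower bounds for polynomials and protocols.
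\emph{Theory of Computing}, 4, 2008.

\bibitem[WWY26]{WWY26}
H.~Wang, P.~Wu, and G.~Yang.
Exponential quantum advantage in numbers-on-forehead communication.
arXiv:2609.40273, 2026.

\bibitem[ZS09]{ZS09}
Z.~Zhang and Y.~Shi.
Communication complexities of symmetric XOR functions.
\emph{Quantum Information and Computation}, 9, 2009.

\end{thebibliography}
}

\end{document}
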